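\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,booktabs,enumitem}
\usepackage[round]{natbib}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}

\title{The Worst Case of Dantzig's Pivot Rule Matches\\ the Upper Bound Theorem on the Exponential Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The simplex method with Dantzig's largest-coefficient rule has been known since 1972 to be exponential in the worst case, but the base of the exponential has remained undetermined. With $d$ variables and $2d$ inequalities, the Klee--Minty cube forces the rule through $2^d$ vertices, whereas the Upper Bound Theorem allows about $2.598^d$. This paper closes the gap. For all $n>d\ge2$, there is a nondegenerate linear program with $d$ variables and $n$ inequalities on which the rule visits at least a fraction $2^{-O(n\log\log n/\log n)}$ of the largest number of vertices that a $d$-polytope with $n$ facets can have. The worst case is therefore $(3\sqrt3/2)^{d-o(d)}$ for $n=2d$, and it is $\varphi^{n-o(n)}$ over all dimensions, where $\varphi$ is the golden ratio. The proof builds a counter whose digits are the vertices of an arbitrary simple polytope, with one control table shared by all digits.
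\end{abstract}
{\it Keywords:} Simplex Method, Dantzig's Rule, Upper Bound Theorem, Worst-Case Complexity

\section{Introduction}\label{sec:intro}

The number of pivots made by the simplex method is one of the oldest topics in optimization and in the theory of polytopes. The original version of the method \citep{dantzig1963} brings into the basis a variable with the largest reduced cost. On a nondegenerate problem it never returns to a vertex. Hence, with $d$ variables and $n$ inequalities, it visits at most $\mu(d,n)$ vertices, where $\mu(d,n)$ is the largest number of vertices of a $d$-polytope with $n$ facets, determined by \citet{mcmullen1970}. In the other direction, \citet{kleeminty1972} showed that the rule can visit all $2^d$ vertices of a deformed cube.

When $n$ and $d$ grow together, these bounds are exponentially far apart: $\mu(d,2d)$ grows like $(3\sqrt3/2)^d$. There is reason to suspect the upper bound. It ignores both the objective and the pivot rule, and it is known that the bound cannot always be attained even by a freely chosen improving path \citep{pfeifleziegler2004}.

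In this work, we show that the upper bound nevertheless gives the true exponential growth rate of Dantzig's rule.

\subsection{Related work}\label{sec:related}

We review the three lines of work that are closest to our result.

\paragraph{Deformed products.} Exponential examples in the style of Klee and Minty are known for the greatest improvement rule \citep{jeroslow1973}, Bland's rule \citep{avischvatal1978} and the steepest edge rule \citep{goldfarbsit1979}; see \citet{black2024} for whole families of rules. \citet{amentaziegler1999} unified the classical examples as deformed products of segments and polygons, and compared the worst case of each rule with $\mu(d,n)$. For fixed $d$, these constructions give the correct order $n^{\lfloor d/2\rfloor}$ for Dantzig's rule. However, a product of segments and polygons with $n$ facets has at most $3^{n/3}<1.443^n$ vertices, and at most $2^d$ when $n=2d$. We are not aware of a larger published growth rate for this rule.

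\paragraph{Monotone paths.} \citet{klee1965} asked for the largest number $M(d,n)$ of vertices on an improving path, with no pivot rule prescribed; see also \citet[Problems 3.11 and 8.41]{ziegler1995}. One has $M(d,n)=\mu(d,n)$ for $d\le4$ \citep{pfeifle2005} and for $n\le d+2$ \citep{gartner2001}, but $M(6,9)<\mu(6,9)$ \citep{pfeifleziegler2004}. A long improving path gives no lower bound for a specified rule, which may take a shortcut at any vertex.

\paragraph{Counters.} Dantzig's rule can be made to run binary counters and to simulate computations \citep{disserskutella2019,fearnleysavani2015,dissermosis2023}. These constructions spend several inequalities on each bit. A bound that matches $\mu(d,n)$ can afford only $o(n)$ inequalities for all of its control logic.

\paragraph{Contribution.} We determine the logarithm of the worst case of Dantzig's rule up to an additive term $o(n)$, uniformly in the dimension (Proposition~\ref{prop:main}). The main step is a construction that turns $T$ copies of \emph{any} simple polytope with $V$ vertices into a program that takes $V^T$ pivots, using $12T+2V$ extra inequalities (Proposition~\ref{prop:counter}). The polytope itself need not have a long improving path. We borrow two classical devices: the reversal of a local objective by a tilted facet \citep{kleeminty1972}, and the rescaling of inequalities to impose priorities on Dantzig's rule \citep[see][]{amentaziegler1999}. The new ingredient is a single table of inequalities that serves all $T$ copies, with a priority that adapts to the copy being served.

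Section~\ref{sec:problem} fixes the model. Section~\ref{sec:construction} presents the construction and the main results, and Section~\ref{sec:conclusion} concludes. The supporting lemmas are proved in Appendices~\ref{app:aux} and~\ref{app:run}.

\section{Problem Statement}\label{sec:problem}

Consider the problem of maximizing a linear function on $\R^d$ subject to $n$ inequalities $a\ge0$. Each $a$ is an affine function, called a \emph{slack}. A vertex is \emph{nondegenerate} if exactly $d$ slacks vanish there, and these slacks are said to be \emph{tight}. A program is \emph{regular} if its feasible region is nonempty and bounded and all of its vertices are nondegenerate. Logarithms are to base $2$.

\paragraph{Dantzig's rule.} At a nondegenerate vertex, the objective has a unique expression
\begin{equation*}
\text{constant}+\sum\nolimits_{a\text{ tight}}r_a\,a .
\end{equation*}
The coefficient $r_a$ is the \emph{reduced cost} of $a$, and $a$ is \emph{improving} if $r_a>0$. To \emph{release} $a$ is to move along the edge on which the other tight slacks stay zero. Dantzig's rule releases an improving slack with the largest reduced cost. Taking the slacks that are tight at the first vertex as coordinates gives the textbook form of the method, for $\max\{c^\top x: Ax\le b,\ x\ge0\}$ started at the origin.

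Let $D(d,n)$ be the largest number such that, for some regular program with $d$ variables and $n$ inequalities and some starting vertex, every run of the rule visits at least $D(d,n)$ vertices. Thus lower bounds on $D(d,n)$ hold however ties are broken.

\paragraph{The upper bound.} We use the Upper Bound Theorem \citep{mcmullen1970} in the following form. A $d$-polytope with at most $n$ facets has at most
\begin{equation}\label{eq:ubt}
\mu(d,n)=\binom{n-\lceil d/2\rceil}{\lfloor d/2\rfloor}+\binom{n-\lfloor d/2\rfloor-1}{\lceil d/2\rceil-1}
\end{equation}
vertices. Equality holds for the polar of the cyclic $d$-polytope with $n$ vertices, which is simple. In particular, no run on a regular program visits more than $\mu(d,n)$ vertices.

\paragraph{Weights and concave objectives.} It is convenient to work in a slightly richer model. Let $\Pi$ be a polytope given by slacks $a$ with positive \emph{weights}, and let
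\begin{equation}\label{eq:concave}
\Phi=\Phi_0+\sum\nolimits_i\min\nolimits_j\psi_{ij},
\end{equation}
where $\Phi_0$ and the \emph{pieces} $\psi_{ij}$ are affine. We call the pieces \emph{generic} if no two pieces of the same minimum agree at a vertex of $\Pi$, and at most one such pair agrees at any point of an edge. This can be arranged by an arbitrarily small change of their constant terms. Then $\Phi$ is affine near each vertex, so reduced costs are defined at every nondegenerate vertex.

\begin{definition}
The \emph{score} of a tight slack is its weight times its reduced cost. A \emph{step} of the \emph{weighted rule} releases an improving slack of largest score and moves to the other end of the edge. The step is \emph{clean} if that end is nondegenerate and $\Phi$ has positive slope on each part of the edge on which it is affine.
\end{definition}

Lemma~\ref{lem:lift} shows that clean steps can be reproduced by Dantzig's rule on a regular linear program.

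\section{A Construction with Provably Optimal Growth Rate}\label{sec:construction}

Fix an integer $T\ge1$ and a simple polytope $Q\subset\R^b$, with $b\ge2$, that has $m$ facets and $V=K+1$ vertices. We build a counter with $T$ digits, each of which stores a vertex of $Q$.

\subsection{The proposed construction}\label{sec:build}

\paragraph{Data attached to $Q$.} Choose an affine function $\ell$ that separates the vertices, and number them so that the heights $s_k=\ell(v_k)$ satisfy $1=s_0<s_1<\dots<s_K=2$. Put
\begin{equation*}
\gamma=\min_k(s_{k+1}-s_k),\qquad \theta=\frac{\gamma}{30},\qquad \kappa=\frac{\gamma^2}{2T},\qquad \tau_k=\frac{s_k+s_{k+1}}2\quad(0\le k<K).
\end{equation*}
For $k<K$, let $E_k$ be an edge of $Q$ whose upper end is $v_{k+1}$. Let $q_k$ be an affine function with $-1\le q_k\le0$ on $Q$ that vanishes on $Q$ exactly along $E_k$. For $0\le j\le K$, set $\alpha_j=s_j^2\in[1,4]$ and $\beta_j=6-2s_j\in[2,4]$, and consider the lines
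\begin{equation}\label{eq:lines}
f_j(\tau)=\alpha_j+\beta_j\tau=6\tau-\tau^2+(\tau-s_j)^2 .
\end{equation}
Their minimum $f$ is increasing and concave, and it passes from $f_k$ to $f_{k+1}$ at $\tau_k$. Moreover,
\begin{equation}\label{eq:cap}
f(2)=8,\qquad f(\tau_{K-1})=6+s_{K-1}\le8-\gamma .
\end{equation}

\paragraph{Scales.} For a large parameter $N$, let
\begin{equation*}
\Omega=N^{2T+1},\qquad C=\Omega^{9T+1},\qquad \delta_t=(C\Omega)^t .
\end{equation*}

\paragraph{The polytope.} Digit $t\in\{1,\dots,T\}$ has variables $x_t\in\R^b$ and $u_t,g_t,z_t,y_t\in\R$. Write $h_t=\ell(x_t)$ and $w_t=u_t+g_t+z_t$. The slacks of digit $t$ are the $m$ \emph{facet slacks} expressing $x_t\in Q$, the four variables $u_t,g_t,z_t,y_t$, and
\begin{equation}\label{eq:slacks}
\begin{gathered}
\bar u_t=1-u_t,\qquad \bar g_t=h_t-y_t-g_t,\qquad \bar z_t=8-\frac\gamma2-z_t,\qquad \bar y_t=\theta(1+w_t)-y_t,\\
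\hat y_t=\frac\theta2+C\Big(w_t+2\sum\nolimits_{i>t}\frac{\delta_i}{\delta_t}\,w_i\Big)-y_t .
\end{gathered}
\end{equation}
In addition, all digits share the \emph{table}
\begin{equation}\label{eq:table}
L_j=\alpha_j+\sum\nolimits_{t}\delta_t\,(\alpha_ju_t+\beta_jg_t-z_t),\qquad 0\le j\le K .
\end{equation}
Let $\Pi$ be the set on which all of these slacks are nonnegative. It is bounded, and on it $w_t\le11$ and $y_t\le12\theta$.

\paragraph{The objective.} We maximize
\begin{equation}\label{eq:objective}
\Phi=\sum\nolimits_tN^{2t}F_t+\sum\nolimits_tN^{2t-1}I_t+S,
\end{equation}
where
\begin{align*}
F_t&=h_t-\frac{y_t}2+\frac{\theta}4w_t,\\
I_t&=\min\Big\{0,\ 1-R_t-\frac4\theta(w_t+y_t)\Big\},\qquad R_t=\frac1{20T}\sum\nolimits_{i<t}(h_i+w_i+2y_i),\\
S&=\min_{0\le k<K}\ \sum\nolimits_t\big(\tau_k^2u_t-2\tau_kg_t+\kappa\,q_k(x_t)\big).
\end{align*}
The constant terms of the pieces are changed by $o(1)$, as $N\to\infty$, to make them generic. We say that $I_t$ is \emph{on} if its second piece is the smaller one, and \emph{off} otherwise. Since $0\le R_t<0.7$ on $\Pi$, the term $I_t$ is off when $w_t=y_t=0$, and on when $w_t+y_t\ge\theta/2$.

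\paragraph{The weights.} Each $L_j$ has weight $1$. A slack of digit $t$ has weight $\Omega^{9(T-t)+r}/\delta_t$, where $r$ is its \emph{rank}:
\begin{center}
\begin{tabular}{l|ccccccccc}
\toprule
slack & $u_t$ & $g_t$ & $z_t$ & $y_t$ & $\bar u_t$ & $\bar y_t$ & $\hat y_t$ & facet slacks & $\bar g_t,\ \bar z_t$\\
rank & 9 & 8 & 7 & 6 & 5 & 4 & 3 & 2 & 1\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Pivot count analysis}\label{sec:analysis}

\begin{proposition}\label{prop:counter}
If there is a simple polytope of dimension $b\ge2$ with $m$ facets and $V$ vertices, then for every $T\ge1$,
\begin{equation*}
D\big(T(b+5)+1,\ T(m+12)+2V\big)\ \ge\ V^T .
\end{equation*}
\end{proposition}

We first describe how a digit advances from $v_k$ to $v_{k+1}$. At rest it has $u=g=z=y=0$ and contributes nothing to the table. When its turn comes, $u$ rises to $1$. This switches on $I_t$, which resets the lower digits. Next, $g$ copies the height of $x$, and $z$ rises until a row of the table is tight. By \eqref{eq:lines} this is row $k$, so the ratio test reads the value of the digit. The point $x$ now starts up some edge of $Q$, but row $k+1$ stops it at a height between $s_k$ and $s_{k+1}$. While the height is held fixed, the small term $S$ steers $x$ to the edge $E_k$, along which it then reaches $v_{k+1}$.

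It remains to return the table to the lower digits before $x$ moves again. Two features make this possible. First, $y$ rises to its bound $\bar y=0$ while $x$ is held, which later turns the reward on $w$ into a penalty. Second, once $w$ is very small the slack $\hat y$ becomes tight and multiplies that penalty by a factor of order $C$. The rows of the table, which had to wait during the steering, then acquire the highest score and are released. Lemma~\ref{lem:scores} shows that the other digits do not interfere, Lemma~\ref{lem:increment} verifies the sequence just described, and Lemma~\ref{lem:counter} assembles the counter.

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
Take $N$ large, and start at the vertex where every digit has $x_t=v_0$ and $u_t=g_t=z_t=y_t=0$. By Lemma~\ref{lem:counter} with $t=T$, every run of the weighted rule begins with $V^T$ clean steps. The polytope $\Pi$ has $T(b+4)$ variables and $T(m+9)+V$ slacks. The objective has $T+1$ minima, with $2T+V-1$ pieces in total. Lemma~\ref{lem:lift} gives the claim.
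\end{proof}

Our main result follows by taking $Q$ extremal and of logarithmic size. For $p,q\ge0$, let
\begin{equation*}
H(p,q)=(p+q)\log(p+q)-p\log p-q\log q .
\end{equation*}

\begin{proposition}\label{prop:main}
There is an absolute constant $c_0$ such that, for all $n>d\ge2$,
\begin{equation}\label{eq:main}
\mu(d,n)\,2^{-c_0\,n\log\log n/\log n}\ \le\ D(d,n)\ \le\ \mu(d,n).
\end{equation}
In particular, $\log D(d,n)=H(d/2,\,n-d)+o(n)$ uniformly in $d$, and
\begin{equation*}
\lim_{d\to\infty}D(d,2d)^{1/d}=\frac{3\sqrt3}{2},\qquad\qquad
\lim_{n\to\infty}\ \max_d\,D(d,n)^{1/n}=\frac{1+\sqrt5}{2}.
\end{equation*}
\end{proposition}

\begin{proof}
The upper bound was noted after \eqref{eq:ubt}. For nonnegative integers $p,q$, one has the standard estimate
\begin{equation}\label{eq:binomial}
\frac{2^{H(p,q)}}{p+q+1}\le\binom{p+q}{p}\le2^{H(p,q)} .
\end{equation}
The function $H$ is symmetric and homogeneous of degree one. It is increasing and concave in each argument, and $H(0,q)=0$. Hence
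\begin{equation}\label{eq:subadd}
H(p+r,q)\le H(p,q)+H(r,q),\qquad H(r,q)\le r\log\frac{e(r+q)}{r}\quad(r>0).
\end{equation}
Together with \eqref{eq:ubt}, these give $\log\mu(d,n)=H(d/2,n-d)+O(\log n)$.

Since $D(d,n)\ge1$, we may assume that $n$ is large. Put
\begin{equation*}
T=\Big\lceil\frac{2n}{\log n}\Big\rceil,\qquad p=\Big\lfloor\frac{d-1-5T}{2T}\Big\rfloor,\qquad q=\Big\lfloor\frac{n-d-9T}{T}\Big\rfloor .
\end{equation*}
By \eqref{eq:subadd}, $H(10T,n)=O(T\log\log n)$. If $p<1$ or $q<1$, then $\min(d/2,n-d)\le10T$. In that case $\log\mu(d,n)=O(T\log\log n)$, and the lower bound follows from $D(d,n)\ge1$.

Otherwise, let $Q$ be the polar of a cyclic polytope, with $b=2p$ and $m=2p+q$. Then $m\le n/T\le\frac12\log n$, so
\begin{equation*}
\binom{p+q}{p}\le V\le2^m\le\sqrt n\le T .
\end{equation*}
The program of Proposition~\ref{prop:counter} has $d'=T(2p+5)+1\le d$ variables. Its number $n'$ of inequalities satisfies $n'-d'=T(q+7)+2V-1\le n-d$. Lemma~\ref{lem:pad} and \eqref{eq:binomial} yield
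\begin{equation*}
\log D(d,n)\ \ge\ T\log V\ \ge\ H(Tp,Tq)-T\log(m+1).
\end{equation*}
Both $d/2-Tp$ and $n-d-Tq$ lie in $[0,10T]$. Thus $H(Tp,Tq)\ge H(d/2,n-d)-2H(10T,n)$ by \eqref{eq:subadd}, and \eqref{eq:main} follows.

The first limit holds because $H(d/2,d)=d\log(3\sqrt3/2)$. For the second, the sum $\sum_k\binom{n-k}{k}$ is the $(n+1)$-st Fibonacci number. By \eqref{eq:ubt}, $\max_d\mu(d,n)$ is within a factor $O(n)$ of this sum.
\end{proof}

\begin{remark}
The estimate \eqref{eq:main} determines the growth rate whenever $d/n$ tends to a limit in $(0,1)$. It says nothing new for fixed $d$, where the error term exceeds $\log\mu(d,n)$. Since $D(d,n)\le M(d,n)\le\mu(d,n)$, the same estimate holds for monotone paths. Thus, on the exponential scale, the worst case of Dantzig's rule is as bad as that of any improving rule.
\end{remark}

\begin{remark}
As in the example of Klee and Minty, the inequalities are scaled very unevenly. The proof also uses more than a fixed order of priorities, because the rows $L_j$ rank below the facet slacks of a digit during the steering and above them afterwards. It therefore does not carry over to Bland's rule.
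\end{remark}

\section{Conclusion}\label{sec:conclusion}

We determined the exponential growth rate of the worst case of the simplex method with Dantzig's rule: it equals the growth rate in the Upper Bound Theorem. The lower bound comes from a counter whose digits are small extremal polytopes and whose control logic is shared, so that almost all inequalities serve to store information. The size of the subexponential factor in \eqref{eq:main} remains open. So do the corresponding growth rates for Bland's rule, the steepest edge rule and the greatest improvement rule.

\begin{thebibliography}{99}
\bibitem[Amenta and Ziegler(1999)]{amentaziegler1999}
Amenta, N. and G.~M. Ziegler (1999). Deformed products and maximal shadows of polytopes. In \emph{Advances in Discrete and Computational Geometry}, Contemporary Mathematics 223, pp. 57--90.

\bibitem[Avis and Chv\'atal(1978)]{avischvatal1978}
Avis, D. and V. Chv\'atal (1978). Notes on Bland's pivoting rule. \emph{Mathematical Programming Study} 8, 24--34.

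\bibitem[Black(2024)]{black2024}
Black, A.~E. (2024). Exponential lower bounds for many pivot rules for the simplex method. arXiv:2403.04886.

\bibitem[Dantzig(1963)]{dantzig1963}
Dantzig, G.~B. (1963). \emph{Linear Programming and Extensions}. Princeton University Press.

\bibitem[Disser and Mosis(2023)]{dissermosis2023}
Disser, Y. and N. Mosis (2023). A unified worst case for classical simplex and policy iteration pivot rules. In \emph{Proceedings of ISAAC 2023}.

\bibitem[Disser and Skutella(2019)]{disserskutella2019}
Disser, Y. and M. Skutella (2019). The simplex algorithm is NP-mighty. \emph{ACM Transactions on Algorithms} 15(1).

\bibitem[Fearnley and Savani(2015)]{fearnleysavani2015}
Fearnley, J. and R. Savani (2015). The complexity of the simplex method. In \emph{Proceedings of STOC 2015}. arXiv:1404.0605.

\bibitem[G\"artner et~al.(2001)]{gartner2001}
G\"artner, B., J. Solymosi, F. Tschirschnitz, P. Valtr, and E. Welzl (2001). One line and $n$ points. In \emph{Proceedings of STOC 2001}.

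\bibitem[Goldfarb and Sit(1979)]{goldfarbsit1979}
Goldfarb, D. and W.~Y. Sit (1979). Worst case behavior of the steepest edge simplex method. \emph{Discrete Applied Mathematics} 1, 277--285.

\bibitem[Jeroslow(1973)]{jeroslow1973}
Jeroslow, R.~G. (1973). The simplex algorithm with the pivot rule of maximizing criterion improvement. \emph{Discrete Mathematics} 4, 367--377.

\bibitem[Klee(1965)]{klee1965}
Klee, V. (1965). Heights of convex polytopes. \emph{Journal of Mathematical Analysis and Applications} 11, 176--190.

\bibitem[Klee and Minty(1972)]{kleeminty1972}
Klee, V. and G.~J. Minty (1972). How good is the simplex algorithm? In \emph{Inequalities III}, pp. 159--175. Academic Press.

\bibitem[McMullen(1970)]{mcmullen1970}
McMullen, P. (1970). The maximum numbers of faces of a convex polytope. \emph{Mathematika} 17, 179--184.

\bibitem[Pfeifle(2005)]{pfeifle2005}
Pfeifle, J. (2005). Long monotone paths on simple 4-polytopes. \emph{Israel Journal of Mathematics} 150, 333--355.

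\bibitem[Pfeifle and Ziegler(2004)]{pfeifleziegler2004}
Pfeifle, J. and G.~M. Ziegler (2004). On the monotone upper bound problem. \emph{Experimental Mathematics} 13(1). arXiv:math/0308186.

\bibitem[Ziegler(1995)]{ziegler1995}
Ziegler, G.~M. (1995). \emph{Lectures on Polytopes}. Springer.
\end{thebibliography}

\appendix

\section{Two Reductions}\label{app:aux}

\begin{lemma}\label{lem:pad}
If $d'\le d$ and $1\le n'-d'\le n-d$, then $D(d',n')\le D(d,n)$.
\end{lemma}

\begin{proof}
Adding a slack that is positive on the whole feasible region shows that $D(d,n+1)\ge D(d,n)$. Next, pick a slack $a$, introduce a variable $\xi$, and replace $a\ge0$ by the two inequalities $a-\xi\ge0$ and $\xi\ge0$. The new program is regular. Subtract a large multiple of $\xi$ from the objective. Then $\xi$ is never improving at a vertex with $\xi=0$, and the other reduced costs there are unchanged. Hence $D(d+1,n+1)\ge D(d,n)$.
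\end{proof}

\begin{lemma}\label{lem:lift}
Let $\Pi$ have $d$ variables and $n$ weighted slacks. Let $\Phi$ in \eqref{eq:concave} have $k$ minima with $P$ pieces in total, and let the pieces be generic. Suppose that every run of the weighted rule from some nondegenerate vertex begins with $\Lambda$ clean steps. Then $D(d+k,\,n+P+k)\ge\Lambda$.
\end{lemma}

\begin{proof}
For each minimum introduce a variable $\zeta_i$, the slacks $\psi_{ij}-\zeta_i$, and a lower bound on $\zeta_i$ that is smaller than every value of $\min_j\psi_{ij}$ on $\Pi$. Maximize the linear function $\Phi_0+\sum_i\zeta_i$. Give all new slacks the same weight $W$. A point of $\Pi$ is lifted by setting $\zeta_i=\min_j\psi_{ij}$.

The lift of a nondegenerate vertex of $\Pi$ is a nondegenerate vertex. Its new tight slacks have reduced cost $-1$, and its old tight slacks have the reduced costs computed from $\Phi$. So the weighted rule has the same choices in both programs. It moves along the lift of the chosen edge until it reaches either the other end or a point where a minimum passes from a piece $\psi_{ij}$ to a piece $\psi_{ij'}$.

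By genericity, the latter point is a nondegenerate vertex of the lifted program. Releasing $\psi_{ij}-\zeta_i$ there continues along the edge, and releasing $\psi_{ij'}-\zeta_i$ goes back. Since the step is clean, the first slack is improving and the second is not. The other new tight slacks have reduced cost $-1$. There are finitely many such vertices, so for large $W$ the rule always releases $\psi_{ij}-\zeta_i$. Thus every run in the lifted program follows $\Lambda$ steps of a run on $\Pi$, passing only through nondegenerate vertices.

Now divide each slack by its weight. This multiplies its reduced cost by the weight, so the weighted rule becomes Dantzig's rule. Finally, perturb the constant terms of all slacks slightly and generically. The program becomes regular. Nondegenerate vertices and the edges between them persist, and reduced costs depend only on the set of tight slacks. Hence the runs described above are unchanged.
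\end{proof}

\section{Analysis of the Run}\label{app:run}

Throughout, $Q$, $\ell$, the $q_k$ and $T$ are fixed, and $N$ is large. The symbols $O(\cdot)$ and $o(\cdot)$ refer to $N\to\infty$, and $c$ denotes positive constants that do not depend on $N$.

\begin{definition}
A digit \emph{rests at} a vertex $v$ of $Q$ if $x=v$ and $u=g=z=y=0$. It is \emph{parked} if $x=v_K$ and $\bar u=\bar g=\bar z=y=0$. A \emph{$t$-configuration} is a point of $\Pi$ at which all digits $i<t$ rest at $v_0$, and all digits $i>t$ rest at arbitrary vertices.
\end{definition}

A resting digit has exactly $b+4$ tight slacks, because $\bar u,\bar g,\bar z,\bar y,\hat y$ are positive for it. These tight slacks determine its variables.

\subsection{Local coordinates}

Fix $t$, and drop the subscript from the variables of digit $t$ and from $F_t$. Define
\begin{equation*}
\nu=u+1/\delta_t,\qquad \lambda_j=\alpha_j\nu+\beta_jg-z=\nu f_j(g/\nu)-z,\qquad \eta=\theta/2+Cw-y .
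\end{equation*}
On all of $\Pi$ we have
\begin{equation}\label{eq:local}
\lambda_j=\frac{L_j}{\delta_t}-\sum_{i\ne t}\frac{\delta_i}{\delta_t}(\alpha_ju_i+\beta_jg_i-z_i),\qquad
\eta=\hat y-2C\sum_{i>t}\frac{\delta_i}{\delta_t}w_i .
\end{equation}
In a $t$-configuration, therefore, $\lambda_j=L_j/\delta_t$ and $\eta=\hat y$. By the \emph{local slacks} we mean the $\lambda_j$ together with the slacks of digit $t$, with $\eta$ in place of $\hat y$. Note that
\begin{equation}\label{eq:ray}
\lambda_k-\lambda_{k+1}=2(s_{k+1}-s_k)(g-\tau_k\nu).
\end{equation}
So $\lambda_k=\lambda_{k+1}=0$ means that $(g,z)=\nu\,(\tau_k,f(\tau_k))$, and all other $\lambda_j$ are then positive.

Table~\ref{tab:states} lists the states through which the digit passes. Each state has $b+4$ tight local slacks. This count includes $b$ facet slacks when $x$ is a vertex of $Q$, and $b-1$ when $x$ is interior to an edge. The formulas for $F$ follow by substitution from \eqref{eq:slacks}.

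\begin{table}[ht]
\centering\small
\caption{The states of a digit that advances from $v_k$ to $v_{k+1}$. In state $8_j$, $0\le j\le k$. In state 3, $\theta'=\theta(1+\beta_k)/4$.}\label{tab:states}
\begin{tabular}{lllll}
\toprule
state & $x$ & other tight slacks & $F$, up to a constant & released\\
\midrule
1 & $v_k$ & $\bar u,g,z,y$ & $h+\frac\theta4(g+z-\bar u)-\frac12y$ & $g$\\[2pt]
2 & $v_k$ & $\bar u,\bar g,z,y$ & $(1+\frac\theta4)h+\frac\theta4(z-\bar u-\bar g)-(\frac12+\frac\theta4)y$ & $z$\\[2pt]
3 & $v_k$ & $\bar u,\bar g,\lambda_k,y$ & $(1+\theta')h-\frac\theta4(1+\alpha_k)\bar u-\theta'\bar g-\frac\theta4\lambda_k-(\frac12+\theta')y$ & a facet\\[2pt]
4 & edge & $\bar u,\bar g,\lambda_k,\lambda_{k+1},y$ & $g+\frac\theta4w+\bar g+\frac12y$ & $y$\\[2pt]
5 & edge & $\bar u,\bar g,\lambda_k,\lambda_{k+1},\bar y$ & $g+\frac{3\theta}4w+\bar g-\frac12\bar y$ & facets, then $\bar g$\\[2pt]
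6 & $v_{k+1}$ & $\bar u,\lambda_k,\lambda_{k+1},\bar y$ & $h-\frac\theta4w+\frac12\bar y$ & $\bar u$\\[2pt]
7 & $v_{k+1}$ & $\lambda_k,\lambda_{k+1},\bar y,\eta$ & $h-\frac\theta4w+\frac12\bar y$ & $\bar y$\\[2pt]
$8_j$ & $v_{k+1}$ & $u,\lambda_j,\lambda_{j+1},\eta$ & $h-(\frac C2-\frac\theta4)w+\frac12\eta$ & $\lambda_{j+1}$\\[2pt]
9 & $v_{k+1}$ & $u,g,\lambda_0,\eta$ & $h-(\frac C2-\frac\theta4)w+\frac12\eta$ & $\lambda_0$\\[2pt]
10 & $v_{k+1}$ & $u,g,z,\eta$ & $h-(\frac C2-\frac\theta4)w+\frac12\eta$ & $\eta$\\
\bottomrule
\end{tabular}
\end{table}

In states 4--6, $g$ and $w$ are functions of $\bar u,\lambda_k,\lambda_{k+1}$ alone, and both decrease with $\bar u$. In state 7,
\begin{equation}\label{eq:w7}
w=\frac{\theta/2+\eta-\bar y}{C-\theta}.
\end{equation}
The term $I_t$ is on in every state, since $u=1$ in states 1--6 and $y\ge\theta/2$ in states 7--10.

Let $a$ be a tight local slack. Keep the other digits and the other tight local slacks fixed. Let $\Delta_a$ be the change in $(x,u,g,z,y)$ per unit of $a$, and let $\rho(a)$ be the corresponding rate of change of $\Phi$. The terms $I_i$ with $i>t$ are off, and those with $i<t$ do not involve digit $t$. Hence
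\begin{equation}\label{eq:rho}
\rho(a)=N^{2t}\,\frac{\partial F}{\partial a}+O\big(N^{2t-1}\|\Delta_a\|\big).
\end{equation}
This estimate holds whichever pieces of $I_t$ and $S$ are used. Consequently, $\Phi$ has positive slope along the whole edge whenever
\begin{equation}\label{eq:clean}
\partial F/\partial a\ \ge\ c\,\|\Delta_a\| .
\end{equation}

In states 1--7, $\|\Delta_a\|=O(1)$ for every $a$. In state 7, \eqref{eq:w7} gives the stronger bound $\|\Delta_\eta\|=O(1/C)$. In states 8--10, $\|\Delta_a\|=O(1)$ for the facet slacks and for $\eta$. For any other $a$ in those states, $(u,g,z)$ changes by $O(1)$, and $y$ changes $C$ times as fast as $w$.

\begin{lemma}\label{lem:scores}
Consider a nondegenerate vertex that is a $t$-configuration with digit $t$ in one of the states of Table~\ref{tab:states}.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item No slack of a digit $i<t$ is improving.
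\item In states 1--7, let $a$ be a tight slack of digit $t$ with reduced cost at least $c$. Then $a$ has a larger score than every tight slack of digit $t$ of lower rank, every tight $L_j$, and every tight slack of a digit $i>t$.
\item In states $8_j$, 9 and 10, the weighted rule releases $L_{j+1}$, $L_0$ and $\hat y$ respectively, and \eqref{eq:clean} holds for the corresponding local slack.
\end{enumerate}
\end{lemma}

\begin{proof}
Express $\Phi$ in terms of the tight local slacks and the variables of the other digits, and substitute \eqref{eq:local}. A slack of digit $t$ then has reduced cost $\rho(a)$, where $\rho(\hat y)$ means $\rho(\eta)$, and $L_j$ has reduced cost $\rho(\lambda_j)/\delta_t$. The reduced cost of a slack of a digit $i\ne t$ is the sum of two parts. The \emph{direct} part is computed with the variables of digit $t$ frozen. The \emph{indirect} part comes from \eqref{eq:local}. It vanishes unless the slack is $u_i$, $g_i$ or $z_i$, and it is bounded by
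\begin{equation}\label{eq:indirect}
O(\delta_i/\delta_t)\Big(\max\nolimits_j|\rho(\lambda_j)|+C|\rho(\eta)|\Big).
\end{equation}
Here only tight slacks are counted, and the term with $\eta$ is absent for $i<t$.

(a) Digit $i$ rests at $v_0$, so releasing any of its slacks increases $R_t$ at a rate of at least $c$. Since $I_t$ is on, the direct part is at most $-cN^{2t-1}+O(N^{2t-2})$. In every state $\rho(\lambda_j)=O(CN^{2t})$, and $\delta_i/\delta_t\le1/(C\Omega)$. So the indirect part is $o(1)$.

(b) In these states $\rho(\lambda_j)=O(N^{2t})$, and $C\rho(\eta)=O(N^{2t})$ if $\eta$ is tight. By \eqref{eq:indirect}, a slack of a digit $i>t$ has reduced cost $O(N^{2T}\delta_i/\delta_t)$. Its weight is at most $\Omega^{9(T-t)}/\delta_i$. Its score, like that of each $L_j$, is therefore at most
\begin{equation}\label{eq:higher}
O(N^{2T})\,\Omega^{9(T-t)}/\delta_t .
\end{equation}
A slack of digit $t$ of rank $r'$ has score $O(N^{2T})\,\Omega^{9(T-t)+r'}/\delta_t$. If $a$ has rank $r\ge1$, its score is at least $c\,\Omega^{9(T-t)+r}/\delta_t$. The claim follows because $\Omega=N^{2T+1}$.

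(c) Let $a$ be one of the tight slacks $u,g,z,\lambda_j$. The rates $\partial w/\partial a$ are nonzero and independent of $N$, with the following signs.
\begin{itemize}[itemsep=0pt]
\item In state $8_j$, releasing $u$ scales $(g,z)$ up. By \eqref{eq:ray}, releasing $\lambda_j$ increases $g$ and releasing $\lambda_{j+1}$ decreases it. In both cases $z$ moves in the same direction as $g$, since all $\beta$'s are positive. So the rate is negative only for $\lambda_{j+1}$.
\item In state 9, the rates for $u,g,\lambda_0$ are $1+\alpha_0$, $1+\beta_0$ and $-1$.
\item In state 10, the rates for $u,g,z$ all equal $1$.
\end{itemize}
By \eqref{eq:rho}, $\rho(a)=-(\frac12+o(1))\,CN^{2t}\,\partial w/\partial a$. Also $\rho(\eta)=(\frac12+o(1))N^{2t}$, and $\rho=O(N^{2t})$ for the facet slacks.

Next let $i>t$, and raise one of $u_i,g_i,z_i$ by $\delta_t/\delta_i$ while keeping the other tight slacks at zero. We compute the response $\Delta w$ of digit $t$ from \eqref{eq:table}.
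\begin{itemize}[itemsep=0pt]
\item In state $8_j$, it is $\tau_j+f(\tau_j)$ for $u_i$, and $-1$ for $g_i$ and $z_i$.
\item In state 9, it is $\alpha_0$, $\beta_0$ and $-1$ for $u_i$, $g_i$ and $z_i$.
\item In state 10, it is $0$.
\end{itemize}
Since $\hat y$ stays zero, $y$ changes by $C(\Delta w+2)\ge C$. Thus $\Phi$ changes by at most $-\frac12CN^{2t}+O(CN^{2t-1})<0$, and none of $u_i,g_i,z_i$ is improving. The other slacks of digit $i$ have no indirect part, so their scores obey \eqref{eq:higher}.

In states $8_j$ and 9, the indicated row of the table has score at least $cCN^{2t}/\delta_t$. Every other improving slack has score $O(N^{2T})\,\Omega^{9T}/\delta_t=o(C/\delta_t)$. In state 10, $\hat y$ has rank 3 and competes only with facet slacks of digit $t$ and with slacks obeying \eqref{eq:higher}. It therefore wins as in (b). Finally, $\partial F/\partial a$ and $\|\Delta_a\|$ both have order $C$ for the slack released in states $8_j$ and 9, and both have order $1$ in state 10. This gives \eqref{eq:clean}.
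\end{proof}

\subsection{Advancing one digit}

\begin{lemma}\label{lem:increment}
Start from a $t$-configuration with digit $t$ in state 1 at $v_k$. Then every run of the weighted rule makes clean steps that move only digit $t$, until that digit rests at $v_{k+1}$ if $k<K$, or is parked if $k=K$.
\end{lemma}

\begin{proof}
We go through Table~\ref{tab:states}. In states 1, 2, 4, 6 and 7, the slack in the last column has the highest rank among the tight slacks of digit $t$, and it satisfies $\partial F/\partial a\ge c$. By \eqref{eq:rho} and Lemma~\ref{lem:scores} it is released, and \eqref{eq:clean} holds. States 8--10 are covered by Lemma~\ref{lem:scores}(c). It remains to justify the choices in states 3 and 5, and to check that each step ends with exactly one new tight slack. In states 1--6 we have $w\ge1$, so $\eta>0$.

\emph{State 1.} As $g$ rises, all $\lambda_j$ increase. The step ends when $g=s_k$, that is, when $\bar g=0$.

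\emph{State 2.} Here $\nu=1+o(1)$. By \eqref{eq:lines}, the smallest $\lambda_j$ is $\lambda_k$, and it vanishes at $z=f(s_k)+o(1)$. If $k=K$, then $\bar z$ vanishes first by \eqref{eq:cap}, and the digit is parked. If $k<K$, then \eqref{eq:cap} shows that $\lambda_k$ vanishes first. From now on $k<K$.

\emph{State 3.} The tight slacks of rank above 2 are $\bar u$ and $y$, and their reduced costs are negative. A facet slack is improving exactly when its edge ascends from $v_k$, and it then satisfies \eqref{eq:clean}. Such an edge exists, so one of these slacks is released. The edge leads to a vertex of height at least $s_{k+1}$. Along it $g=h$ and $\lambda_k=0$. By \eqref{eq:ray}, the step ends earlier, with $\lambda_{k+1}=0$ at $h=\tau_k\nu$. Throughout, $z\le f(\tau_k)\nu\le8-\gamma+o(1)$, so $\bar z>0$.

\emph{State 4.} The variables $u,g,z$ are fixed, and $h=g+y$ rises with $y$. The slack $\bar y$ vanishes at $y=\theta(1+w)\le12\theta=0.4\gamma$. The height reached, $h^*=\tau_k\nu+y$, lies strictly between $s_k$ and $s_{k+1}$, because $s_{k+1}-\tau_k\ge\gamma/2$. So no new facet of $Q$ is met.

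\emph{State 5.} The tight slacks of rank above 2 are $\bar u$ and $\bar y$, and their reduced costs are negative. Releasing a facet slack keeps $u,g,z,y,h$ fixed and moves $x$ along an edge of the slice $Q^*=Q\cap\{\ell=h^*\}$. This slice is a simple polytope, since it contains no vertex of $Q$.

Only the term $S$ varies on the slice. Its $j$-th piece equals
\begin{equation*}
(\tau_j-g)^2-g^2+\kappa\sum\nolimits_iq_j(x_i)+o(1).
\end{equation*}
Here $g=\tau_k+o(1)$, $|\tau_j-\tau_k|\ge\gamma$ for $j\ne k$, and $\kappa\sum_iq_j(x_i)\in[-\gamma^2/2,0]$. Hence the $k$-th piece is the smallest on all of $Q^*$, and $\Phi=\kappa q_k(x)+\text{constant}$ there. The reduced costs of the facet slacks are thus determined by the set of tight facets. They belong to a finite set that does not depend on $N$, so the positive ones are at least $c$.

By Lemma~\ref{lem:scores}, the rule makes clean steps in $Q^*$ until $q_k$ is maximal. The lower end of $E_k$ has height at most $s_k$, so $E_k$ crosses $Q^*$, and the crossing point is the unique maximizer. There, no slack of digit $t$ of rank above 1 is improving, while $\partial F/\partial\bar g=1$. So $\bar g$ is released and \eqref{eq:clean} holds. The point $x$ ascends $E_k$, and the step ends at $v_{k+1}$.

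\emph{State 6.} The vector $(\nu,g,z)$ shrinks proportionally. The variable $y=\theta(1+w)$ decreases, and $\bar g$ increases. The slack $\eta=(C-\theta)w-\theta/2$ vanishes when $w$ has order $1/C$. This happens before $u$ vanishes, since $u=0$ corresponds to $w=O(1/\delta_t)=o(1/C)$.

\emph{State 7.} The shrinking continues with $y=\theta/2+Cw$, and $\bar y$ increases. The step ends at $u=0$, where $(g,z)=(\tau_k,f(\tau_k))/\delta_t$ is still positive. This is state $8_k$.

\emph{States 8--10.} Here $w$ and $y$ do not increase, and $\bar u,\bar g,\bar z,\bar y$ stay positive. In state $8_j$, the point $\delta_t(g,z)$ moves to the left along the graph of $f_j$. For $j\ge1$ it stops at abscissa $\tau_{j-1}$, which is state $8_{j-1}$. For $j=0$ it stops at $g=0$, which is state 9; the other $\lambda_j$ are positive there because $\alpha_j>\alpha_0$. In state 9, $z$ falls to $0$. In state 10, $y$ falls from $\theta/2$ to $0$. The digit then rests at $v_{k+1}$.
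\end{proof}

\subsection{The counter}

\begin{lemma}\label{lem:counter}
Start from a $t$-configuration in which digit $t$ rests at $v_0$. Then every run of the weighted rule reaches a $t$-configuration in which digit $t$ is parked. It does so by at least $V^t$ steps, all of which are clean, and it does not move the digits $i>t$.
\end{lemma}

\begin{proof}
We use induction on $t$. For $k=0,\dots,K$, we describe a \emph{round} that starts from a $t$-configuration with digit $t$ resting at $v_k$.

\paragraph{The lower digits run.} If $t>1$, the starting point is also a $(t-1)$-configuration. By induction, after at least $V^{t-1}$ clean steps, digit $t-1$ is parked and the digits below it rest at $v_0$. No $L_j$ or $\hat y_i$ is tight at this vertex, and $I_t$ is off. In terms of the tight slacks of digit $t-1$,
\begin{equation*}
F_{t-1}=\text{constant}+\big(1+\tfrac\theta4\big)h_{t-1}-\tfrac\theta4\big(\bar u_{t-1}+\bar g_{t-1}+\bar z_{t-1}\big)-\big(\tfrac12+\tfrac\theta4\big)y_{t-1}.
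\end{equation*}
Since $x_{t-1}=v_K$, all of their reduced costs are at most $-cN^{2t-2}$. The digits below $t-1$ have no improving slack either, because $I_{t-1}$ is on, as in Lemma~\ref{lem:scores}(a).

\paragraph{Digit $t$ starts.} Now, or at the outset if $t=1$, no slack of a lower digit is improving, and no row of the table is tight. All reduced costs are $O(N^{2T})$. The slack $u_t$ has reduced cost $(\theta/4+o(1))N^{2t}$. Its weight is at least $\Omega$ times that of any other slack of the digits $i\ge t$, so it is released. The step ends at $u_t=1$. It is clean, since all pieces of $N^{2t-1}I_t$ and $S$ have slope $O(N^{2t-1})$.

\paragraph{The lower digits are reset.} Suppose that $t>1$. Consider the face of $\Pi$ on which only digit $t-1$ varies and $y_{t-1}=0$. On it, $L_j\ge\delta_t-8\delta_{t-1}>0$, and $\bar y_i,\hat y_i>0$ for every $i$. The face is therefore given by
\begin{equation*}
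x_{t-1}\in Q,\qquad 0\le u_{t-1}\le1,\qquad 0\le g_{t-1}\le h_{t-1},\qquad 0\le z_{t-1}\le8-\gamma/2,
\end{equation*}
and all of its vertices are nondegenerate.

The term $I_t$ is on. As a function of the digits below $t$, the objective is therefore $-N^{2t-1}R_t$ plus terms of slope $O(N^{2t-2})$. The function $R_t$ has nonzero slope on every edge of the face. Releasing a slack of a digit below $t-1$ increases $R_t$. So does releasing $y_{t-1}$, which has coefficient 2 in the sum defining $R_t$ and lowers $g_{t-1}$ at a rate of at most 1.

Hence the improving slacks of the lower digits are exactly those that decrease $R_t$ within the face, and releasing any of them is a clean step. Each has score at least $c/\delta_{t-1}=cC\Omega/\delta_t$. The slacks of the digits $i\ge t$ have scores $O(N^{2T})\,\Omega^{9T}/\delta_t$, which are smaller. So the rule stays in the face until it reaches the unique minimizer of $R_t$, at which digit $t-1$ rests at $v_0$.

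\paragraph{Digit $t$ advances.} We now have a $t$-configuration with digit $t$ in state 1 at $v_k$. By Lemma~\ref{lem:increment}, the run reaches the start of the next round if $k<K$, and parks digit $t$ if $k=K$.

There are $V$ rounds. Each has at least $V^{t-1}$ steps if $t>1$, and at least one step if $t=1$. The total is at least $V^t$.
\end{proof}

\end{document}
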